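\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Hypothesis}[Theorem]{Hypothesis}
\newtheorem{Notation}[Theorem]{Notation}

\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}\newcommand{\cC}{\mathcal C}
\newcommand{\bF}{\mathbb F}\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}\newcommand{\bV}{\mathbb V}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\GU}{GU}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\SU}{SU}
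\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sc}{Sc}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Unipotent blocks of finite classical groups up to Morita equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Morita equivalence, splendid Morita equivalence, unipotent block, principal block, Scott module, Glauberman correspondence, Weil representation, decomposition matrix}
\subjclass[2020]{20C20, 20C33, 16D90}

\begin{abstract}
We prove that the unipotent $\ell$-blocks of a finite classical group $G(q)$ depend, up to Morita equivalence over a complete discrete valuation ring, only on the closed subgroup of $\bZ_\ell^\times$ generated by $q$. There is no restriction on the rank, on the prime $\ell$ or on the defect groups. In particular, the principal $2$-block depends only on $(q-1)_2$ and $(q+1)_2$. The main step shows that, for suitable primes $r$, the Glauberman correspondence between the unipotent blocks of $G(q^r)$ and $G(q)$ is induced by a splendid Morita equivalence.
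\end{abstract}

\maketitle

\section{Introduction}

Let $\ell$ be a prime and let $\cO$ be a sufficiently large complete discrete valuation ring of characteristic $0$ with algebraically closed residue field $k$ of characteristic $\ell$. A series $G(q)$ of groups of Lie type contains infinitely many $\ell$-blocks with the same defect group, and any classification of blocks has to decide which values of $q$ give equivalent ones. For fusion systems there is a clean answer. Broto, M{\o}ller and Oliver \cite{BMO12} proved that the $\ell$-fusion system of $G(q)$ depends only on the closed subgroup $\overline{\langle q\rangle}$ of $\bZ_\ell^\times$ generated by $q$.

Koshitani, Lassueur and Sambale \cite[Theorem 1.2(b)]{KLS23} found the same behaviour for principal $2$-blocks with wreathed defect groups. They showed that in each of four series of linear and unitary groups of degree $2$ and $3$, these blocks are splendidly Morita equivalent once $(q-1)_2$ and $(q+1)_2$ are fixed. The aim of this article is to treat the classical groups of every rank, at every prime.

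\begin{Theorem}\label{thm:main}
Let $G$ be one of the series
\[
\GL_n,\quad \GU_n,\quad \SL_n,\quad \SU_n,\quad \Sp_{2n},\quad \SO_{2n+1},\quad \SO^+_{2n},\quad \SO^-_{2n}.
\]
Let $q_1,q_2$ be prime powers, not divisible by $\ell$, such that $\overline{\langle q_1\rangle}=\overline{\langle q_2\rangle}$ in $\bZ_\ell^\times$. Then the sum of the unipotent blocks of $\cO G(q_1)$ is Morita equivalent to the sum of the unipotent blocks of $\cO G(q_2)$.
\end{Theorem}

For $\ell=2$ the principal block is the only unipotent block of these groups. Spelling out the hypothesis therefore gives the following.

\begin{Corollary}\label{cor:main}
Let $G$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item[\rm(a)] For odd $q$, the Morita equivalence class of the principal $2$-block of $G(q)$ depends only on $(q-1)_2$ and $(q+1)_2$.
\item[\rm(b)] For odd $\ell\nmid q$, the Morita equivalence classes of the unipotent $\ell$-blocks of $G(q)$ depend only on the order $d$ of $q$ modulo $\ell$ and on $(q^d-1)_\ell$.
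\end{enumerate}
The same holds for the decomposition matrices, up to the order of rows and columns.
\end{Corollary}

Puig \cite{Pui90} determined the source algebra of the principal block when $\ell$ divides $q-1$ and not the order of the Weyl group. Decomposition numbers are described by $q$-Schur algebras for $\GL_n$ \cite{DJ89} and at linear primes \cite{GrH97}. They are not known in general, and our proof does not compute them. There are also two recent general results. A proof of Donovan's conjecture has been announced \cite{Ope26}, and Eteve \cite{Ete26} has shown that the Morita class of the unipotent blocks over $\bF_\ell$ is constant on some $\ell$-adic neighbourhood of each $q$. Neither gives Theorem~\ref{thm:main}, in which $q_1$ and $q_2$ need not even be congruent modulo $\ell$.

We pass between distant values of $q$ by a field extension of large prime degree. This is our second main result.

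\begin{Theorem}\label{thm:glauberman}
Let $G(q)$ be $\GL_n(q)$, $\GU_n(q)$, or the full isometry group of an $n$-dimensional symplectic or orthogonal space over $\bF_q$. In the orthogonal case assume that $n$ is even or $\ell=2$. Let $q$ be a power of a prime $p>4n$ with $p\ne\ell$. Let $r\nmid 2p\ell(\ell-1)$ be a prime such that the order of $q$ modulo $r$ is odd and greater than $2n$. Then the following assertions hold.
\begin{enumerate}
\item[\rm(a)] The sums of the unipotent blocks of $\cO G(q)$ and $\cO G(q^r)$ are splendidly Morita equivalent, by an equivalence which induces the Glauberman correspondence on characters.
\item[\rm(b)] On the principal blocks this equivalence is induced by the Scott module $\Sc(G(q)\times G(q^r),\Delta P)$, where $P$ is a Sylow $\ell$-subgroup of $G(q)$.
\item[\rm(c)] The sums of the unipotent blocks of the subgroups of determinant $1$ are splendidly Morita equivalent as well.
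\end{enumerate}
\end{Theorem}

Watanabe \cite{Wat99} showed that in such a situation the Glauberman correspondence gives an isotypy. For $\ell$-solvable groups, Harris and Linckelmann \cite{HL02} obtained Morita equivalences.

As in \cite{KLS23}, we build a stable equivalence from local data and then show, by stripping off composition factors, that it preserves simple modules. Three points make this possible in arbitrary rank. First, the eigenspaces of the field automorphism provide a canonical virtual bimodule, in the spirit of \cite{BP20}, so that we only have to prove that its coefficients are non-negative. Secondly, we work equivariantly with respect to automorphism groups. This makes an induction on local subgroups work, and replaces the Brauer indecomposability of Scott modules. Thirdly, iterated theta lifts, modelled on the Kraft--Procesi construction of nilpotent orbit closures \cite{KP82}, give a unitriangular family of modules on which the virtual bimodule can be evaluated.

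We do not claim that the equivalences of Theorem~\ref{thm:main} are splendid for all $q_1,q_2$, because we change the defining characteristic by an integral form of Eteve's continuity theorem. Exceptional groups are not covered.

This paper is organised as follows. Section~\ref{sec:not} fixes notation and Section~\ref{sec:pre} contains general lemmas. Section~\ref{sec:class} describes the local subgroups and the test modules. Their unitriangularity is proved in Sections~\ref{sec:nilp} and~\ref{sec:symb}. Section~\ref{sec:pos} contains the positivity argument, and Section~\ref{sec:proofs} the proofs of the two theorems. The continuity statement is proved in Appendix~\ref{app}.

\section{Notation}\label{sec:not}

Modules are finitely generated, and modules over $\cO$ are lattices. For an $\ell$-group $Q$ we write $\Br_Q$ for the Brauer homomorphism and $M(Q)$ for the Brauer construction. A Morita equivalence is \emph{splendid} if it is induced by an $\ell$-permutation bimodule. We refer to \cite{Lin18} for block theory and to \cite[Chapter 13]{Isa76} for coprime action.

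In Theorem~\ref{thm:main}, $G(q)$ is the group of rational points of the connected group with the indicated root datum. For such a group $G$, let $e_G\in\cO G$ be the central idempotent belonging to the union of the Lusztig series $\mathcal E(G,s)$ with $s$ an $\ell$-element \cite{BM89}. The blocks of $\cO Ge_G$ are the \emph{unipotent blocks}. We set $e_{\mathrm O(V)}:=e_{\SO(V)}$ and extend the notation to direct products. The idempotent $e_G$ is that of the principal block in the following cases:
\begin{itemize}
\item $\ell=2$ and $G$ is classical \cite[Theorem 21.14]{CE04};
\item $G=\GL_n(q)$ and $\ell\mid q-1$, or $G=\GU_n(q)$ and $\ell\mid q+1$ \cite{FS82}.
\end{itemize}

Until the end of Section~\ref{sec:pos} we fix a prime $r\nmid 2\ell(\ell-1)$, a group $\langle\sigma\rangle$ of order $r$ and a primitive $r$-th root of unity $\zeta\in\cO$. Let $\lambda$ be the character $\sigma\mapsto\zeta$, and let $\varepsilon_j\in\cO\langle\sigma\rangle$ be the idempotent of $\lambda^j$. We abbreviate $\lambda^j\otimes Y$ to $\lambda^jY$. A \emph{virtual module} is a $\bZ[\zeta]$-linear combination of isomorphism classes of indecomposable modules. It is \emph{effective} if it is the class $[Y]$ of a module. The Grothendieck group with respect to exact sequences is denoted by $G_0$.

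\section{Preliminaries}\label{sec:pre}

A \emph{Glauberman pair} $(L,L')$ consists of a finite group $L'$ of order prime to $r$, with an action of $\sigma$, such that $L:=C_{L'}(\sigma)$ has index prime to $\ell$. Set $\hat L:=L'\rtimes\langle\sigma\rangle$. By coprime action, $L$ is the only $\sigma$-fixed point of $L'/L$, and every $\sigma$-stable $\ell$-subgroup of $L'$ lies in $L$. Hence $\sigma$-stable subgroups and quotients of $L'$ again give Glauberman pairs.

For a module $Y$ of $\hat L$, or of $L\times\langle\sigma\rangle$, define the virtual $L$-module
\[
\tau(Y):=\sum_{j=0}^{r-1}\zeta^j[\varepsilon_jY].
\]
The map $\tau$ respects direct sums and tensor products. Since $\tau(\lambda Y)=\zeta\tau(Y)$, we have $\tau(Y)=0$ whenever $\lambda Y\cong Y$.

\begin{Lemma}\label{lem:fixed}
Let $(L,L')$ be a Glauberman pair.
\begin{enumerate}
\item[\rm(a)] As $\cO\hat L$-modules, $\cO[L'/L]\cong\cO\oplus U$ with $\lambda U\cong U$.
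\item[\rm(b)] Let $H'\unlhd L'$ be $\sigma$-stable and let $H:=H'\cap L$. Then $\tau(Y^{H'})=\tau(Y)^H$ for every $\cO\hat L$-module $Y$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) The trivial module splits off because $\ell\nmid|L':L|$. An $\ell$-permutation module is determined by the Brauer characters of its Brauer constructions. So it suffices to show that $\langle Q,s\rangle$ has exactly one fixed point on $L'/L$ whenever $Q$ is an $\ell$-subgroup and $s\in N_{\hat L}(Q)\setminus L'$. After conjugation, $\sigma\in\langle s\rangle$. Then $s\in L\times\langle\sigma\rangle$, and $Q\le L$ because $Q$ is $\sigma$-stable. Thus $L$ is the unique fixed point.

(b) Apply (a) to the pair $(L,H'L)$. As modules for $L\times\langle\sigma\rangle$ we get
\[
Y^H\cong\Hom_{H'}(\cO[H'/H],Y)\cong Y^{H'}\oplus\Hom_{H'}(U,Y),
\]
and $\tau$ vanishes on the last summand.
\end{proof}

Let $f$ be the sum of the $\sigma$-stable block idempotents of $\cO L'$. Each of these blocks has a $\sigma$-stable defect group, which lies in $L$. By Watanabe's theorem \cite{Wat99}, all irreducible characters $\chi'$ of such a block are $\sigma$-stable. Moreover, their Glauberman correspondents $\chi$ form a block of $L$, and $\chi(1)_\ell=\chi'(1)_\ell$. The canonical extension $\hat\chi$ of $\chi'$ to $\hat L$ satisfies $\hat\chi(\sigma g)=\pm\chi(g)$ for $g\in L$, with a sign independent of $g$. Put
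\[
z:=|L':L|^{-1}\sum_{g\in L'/L}g\sigma g^{-1}\in Z(\cO\hat L).
\]
Let $\hat e$ be the sum of the blocks of $\cO\hat L$ whose central character over $k$ sends $z$ into $\bF_\ell^\times$.

The element $z$ acts as $0$ on the irreducible characters induced from $L'$, and as $\pm\zeta^j\chi(1)/\chi'(1)$ on $\lambda^j\hat\chi$. As $r\nmid\ell(\ell-1)$, the characters of $\hat e$ are exactly the $\hat\chi$. Hence $f$ is the orthogonal sum of the $r$ twists of $\hat e$, and multiplication by $\hat e$ is an isomorphism $\cO L'f\to\cO\hat L\hat e$. We use it to regard modules in $f$ as $\hat L$-modules. Every $\hat L$-module $Y$ with $fY=Y$ then has the form $\bigoplus_j\lambda^jY_j$, where the $Y_j$ are $L'$-modules in $f$.

Write $B:=\cO\hat L\hat e$, and define virtual $(L,L')$- and $(L',L)$-bimodules
\[
\gamma_L:=\sum_j\zeta^j[\varepsilon_jB],\qquad \gamma_L^*:=\sum_j\zeta^{-j}[B\varepsilon_j].
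\]
For an $L'$-module $Y$ in $f$ we have $\gamma_LY:=\gamma_L\otimes_{L'}Y=\tau(Y)$. In particular $\gamma_L$ sends $\chi'$ to $\pm\chi$. It therefore maps $G_0(kL'f)$ into $G_0(kL)$, with integer coefficients.

\begin{Lemma}\label{lem:orth}
We have $\gamma_L^*\otimes_L\gamma_L=[\cO L'f]$.
\end{Lemma}

\begin{proof}
For each $i$, Lemma~\ref{lem:fixed}(a) gives isomorphisms of $(L',L')$-bimodules
\[
\bigoplus_jB\varepsilon_j\otimes_L\varepsilon_{j+i}B\cong B\otimes_{L\times\langle\sigma\rangle}\lambda^{-i}B
\cong\hat e\bigl(\cO[L'/L]\otimes\lambda^{-i}B\bigr)\cong\hat e(\lambda^{-i}B)\oplus\hat e(U\otimes B).
\]
The first summand is $B$ for $i=0$ and is zero otherwise. The second is independent of $i$. Multiply by $\zeta^i$ and sum over $i$.
\end{proof}

The next lemma is a form of the stripping-off method of \cite[Lemma A.1]{KMN11}.

\begin{Lemma}\label{lem:strip}
Let $A'$, $A$ be symmetric $k$-algebras. Let $\Phi$ be an exact functor from $A'$-modules to $A$-modules which preserves projectives and is fully faithful on stable categories. Assume that $\Phi$ maps a set $\cS'$ of simple modules bijectively to a set $\cS$ of simple modules. Let $Y'$ and $Y$ be modules such that:
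\begin{enumerate}
\item[\rm(i)] counting multiplicities, $Y'$ has exactly one composition factor $S'$ outside $\cS'$, and $Y$ has exactly one composition factor $S$ outside $\cS$;
\item[\rm(ii)] $\Phi Y'$ is stably isomorphic to $Y$;
\item[\rm(iii)] $\dim\Hom(Y',T)=\dim\Hom(Y,\Phi T)$ for all $T\in\cS'$.
\end{enumerate}
Then $\Phi S'$ is stably isomorphic to $S$, and $[Y':T]=[Y:\Phi T]$ for all $T\in\cS'$.
\end{Lemma}

\begin{proof}
The multiplicity of the projective cover $P(T)$ as a summand of $Y'$ is $\dim\Hom(Y',T)-\dim\underline{\Hom}(Y',T)$. By (ii) and (iii) it equals the multiplicity of $P(\Phi T)$ in $Y$. Replace all these summands by their radicals $\Omega T$ and $\Omega\Phi T$. This preserves (i) and (ii), and removes corresponding composition factors on the two sides. Now $Y'$ has no subquotient $P(T)$, and $Y$ has no subquotient $P(\Phi T)$, with $T\in\cS'$.

An embedding $T\to Y'$ with $T\in\cS'$ is then stably non-zero. It corresponds to an embedding $\Phi T\to Y$, and conversely. Comparing cones shows that $Y'/T$ and $Y/\Phi T$ again satisfy (i) and (ii). Simple quotients are removed in the same way. The process stops when neither module has a submodule or quotient in $\cS'$, respectively $\cS$. By (i) the modules are then $S'$ and $S$.
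\end{proof}

Finally, we need an equivariant form of an observation of Linckelmann \cite{Lin96}.

\begin{Lemma}\label{lem:projfree}
Let $G'\unlhd D$ be finite groups and let $J:=J(\cO G')\cO D$. Let $M$ be an indecomposable right $\cO D$-module which is projective over $G'$. If $M$ is not projective, then $M/MJ$ has no non-zero projective summand as an $\cO D/J$-module. If $M$ is projective, then $M/MJ$ is an indecomposable projective $\cO D/J$-module which determines $M$.
\end{Lemma}

\begin{proof}
The second assertion holds because $J\subseteq J(\cO D)$. Suppose that $P/PJ$ is a summand of $M/MJ$, with $P\ne0$ projective. Lift its inclusion to a map $P\to M$. This is a map of projective $\cO G'$-modules which is injective modulo the radical, so it is split injective over $G'$. As $P$ is relatively $\cO$-injective, the map splits over $D$.
\end{proof}

\section{Classical groups and Weil modules}\label{sec:class}

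\begin{Hypothesis}\label{hyp}
Until the end of Section~\ref{sec:pos}, $N\ge2$ is an integer and $q$ is a power of a prime $p>2N$ with $p\ne\ell,r$. The order of $q$ modulo $r$ is odd and greater than $N$. We let $\sigma$ act on $\bF_{q^r}$ by $x\mapsto x^q$.
\end{Hypothesis}

We have $(q^{ri}-1)_\ell=(q^i-1)_\ell$ for all $i$, and $r\nmid q^{ri}-1$ for $1\le i\le N$. So $(\GL_N(q),\GL_N(q^r))$ is a Glauberman pair.

\begin{Notation}
Let $E$ be a finite product of finite extension fields of $\bF_q$, with an $\bF_q$-linear involution. It is a product of \emph{components}, each being a field or a product of two fields interchanged by the involution. A \emph{formed space} is an $E$-module $V$ with $\dim_{\bF_q}V\le N$, carrying a non-degenerate form which is hermitian or skew-hermitian on each component. Its isometry group $G(V)$ is a product of general linear, unitary, symplectic and orthogonal groups.

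Assume that $V$ is faithful. Set $G:=G(V)$, $e:=e_G$ and $Z:=G\cap E$. Let $A:=\End_E(V)$, with its adjoint involution, and let $K$ be the group of $\bF_q$-algebra automorphisms of $A$ commuting with the involution. Then $G/Z\unlhd K$. By the Skolem--Noether theorem, the elements of $K$ are induced by semilinear similitudes of $V$. In particular $r\nmid|K|$. A dash denotes extension of scalars to $\bF_{q^r}$, as in $V'$, $G'$, $Z'$, $e'$. The group $K$ acts on $G'$ and commutes with $\sigma$.
\end{Notation}

Call a component \emph{ordinary} if the corresponding factor of $Z$ has order divisible by $\ell$. We say that $V$ is \emph{admissible} if at most one component is not ordinary, and this component has fixed field $\bF_q$ and is not orthogonal of odd dimension. For $\ell=2$ every component is ordinary. For odd $\ell$ the ordinary components are linear or unitary. In both cases, the only unipotent block of an ordinary component is the principal block.

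\begin{Lemma}\label{lem:local}
Let $V$ be admissible and let $Q\le K$ be an $\ell$-subgroup. Then $A^Q$ is the algebra with involution of an admissible space $V_Q$. Moreover $C_{G'}(Q)=G(V_Q')$, and $\Br_Q$ maps $e'$ and $\hat e$ to the corresponding idempotents for $V_Q$.
\end{Lemma}

\begin{proof}
As $p\nmid|Q|$, the algebra $A^Q$ is semisimple. The sum $V_Q$ of its simple modules has dimension at most $N$, and carries a form inducing the involution. Taking $Q$-fixed points commutes with extension of scalars, so $C_{G'}(Q)=G(V_Q')$.

For admissibility and the claim on $e'$, we may treat the ordinary components and the remaining component separately. Suppose first that all components are ordinary. Then every $Q$-orbit of components supports a $Q$-fixed element of $Z$ of order $\ell$. Hence all components of $A^Q$ are ordinary, and Brauer's third main theorem for $G'\rtimes Q$ gives the claim.

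Suppose next that there is a single component, which is not ordinary. Then $\ell$ is odd, $\ell\nmid|Z|$, and $K/(G/Z)$ is a $2$-group. So we may assume that $1\ne Q\le G$. Choose $x\in Z(Q)$ of order $\ell$. The algebra $A^{\langle x\rangle}$ is the product of $\End_E(V^x)$ and of ordinary components. In the orthogonal case $\dim V^x$ is even. Thus $A^{\langle x\rangle}$ comes from an admissible space, and $\Br_{\langle x\rangle}(e')=e_{C_{G'}(x)}$ by \cite[Th\'eor\`eme 3.2]{BM89}. Since $Q$ acts on $A^{\langle x\rangle}$, we conclude by induction on $\dim A$.

Finally, by Sylow's theorem for the prime $r$, the conjugates of $\sigma$ centralised by $Q$ form a single $C_{G'}(Q)$-class. Its size is congruent to $|G':G|$ modulo $\ell$. So $\Br_Q(z)$ is the element $z$ for $V_Q$. Over $k$, the idempotent $\hat e$ is the spectral idempotent of $z$ for the set $\bF_\ell^\times$, and the last claim follows.
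\end{proof}

Fix a non-trivial character $\psi\colon\bF_q\to\cO^\times$. For a symplectic $\bF_q$-space $\bV$, let $\omega$ be the Weil representation of $\Sp(\bV)$, realised over $\cO$ in a Schr\"odinger model. We use the following standard facts, see \cite{Ger77,Tho08}. The central character is rescaled by a fixed constant so that (W3) holds as written.
\begin{enumerate}
\item[(W1)] $\omega$ is multiplicative for orthogonal sums. The stabiliser $\GL(U)$ of a Lagrangian decomposition $\bV=U\oplus U^*$ acts as on $\cO[U]$, twisted by the quadratic character of the determinant.
\item[(W2)] If $g-1$ is invertible, then $\omega(g)=\pm1$, and the sign depends only on $\det(g-1)$.
\item[(W3)] If $\xi\in\mathfrak{sp}(\bV)$ and $\xi^{2N-1}=0$, then $\omega(\exp\xi)=|\bV|^{-1/2}\sum_{v\in\bV}\psi\langle\xi v,v\rangle$.
\end{enumerate}

Let $V$, $W$ be formed spaces over $E$ of opposite sign on every component. For $T\in\Hom_E(V,W)$ define $T^*$ by $(Tv,w)=(v,T^*w)$. Write $\kappa(x,y)$ for the $\bF_q$-trace of $xy$. Then $\langle T,T_1\rangle:=\kappa(T^*,T_1)$ is a symplectic form on $\Hom_E(V,W)$, invariant under $G(V)\times G(W)$.

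\begin{Notation}
A \emph{chain} consists of formed spaces $V=V_0,V_1,\dots,V_m=0$ over $E$ of alternating signs, together with a linear character $\theta$ of $G\times H$, where $H:=\prod_{j\ge1}G(V_j)$. We require that $\theta^2=1$ and that $\theta$ factors through the determinants. Set
\[
\bV:=\bigoplus_{j\ge 1}\Hom_E(V_{j-1},V_j),\qquad X:=(\theta\otimes\omega)^H .
\]
An \emph{isomorphism of chains} is a sequence of semilinear similitudes which have the same automorphism of $E$ and the same multiplier, and which respects $\theta$. It induces an isometry of the spaces $\bV$.

Since $r$ is odd, $\theta$ extends uniquely to a character $\theta'$ of the same kind of $G'\times H'$. We obtain $\omega'$ and the $\cO G'$-module $X'$ by extension of scalars, using the character $\psi\circ r^{-1}\Tr_{\bF_{q^r}/\bF_q}$.
\end{Notation}

\begin{Lemma}\label{lem:weil}
Let a group $\cN$ of order prime to $r$ act on $\bV$ by isometries. Then $\cN\times\langle\sigma\rangle$ acts on $\omega'$, and $\tau(\omega')=[\omega]$.
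\end{Lemma}

\begin{proof}
Regard $\bV'=\bV\otimes\bF_{q^r}$ as a symplectic $\bF_q$-space, using the form $r^{-1}\Tr(xy)$ on $\bF_{q^r}$. Then $\sigma$ is an isometry, and $\omega'$ is the Weil representation of this space. As an $\bF_q\langle\sigma\rangle$-module, $\bF_{q^r}$ is regular. Since $q$ has odd order modulo $r$, no non-trivial simple constituent is self-dual. Therefore $\bF_{q^r}=\bF_q\perp(F_+\oplus F_-)$, where $F_\pm$ are $\sigma$-stable and isotropic.

By (W1), $\omega'\cong\omega\otimes\cO[\bV\otimes F_+]$. The quadratic character disappears because symplectic maps have determinant $1$ and $\sigma$ has odd order. Now $\sigma$ fixes no non-zero vector of $\bV\otimes F_+$. As $r\nmid|\cN|$, it permutes the non-zero $\cN$-orbits freely. Hence $\tau(\cO[\bV\otimes F_+])=[\cO]$.
\end{proof}

The next two sections prove the following result.

\begin{Proposition}\label{prop:triang}
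Let $V$ be admissible. There is a finite poset $I$ with an action of $K$, and a chain $c_i$ for each $i\in I$, with the following properties.
\begin{enumerate}
\item[\rm(a)] The modules $X_i$ and $X_i'$ of $c_i$ lie in $e$ and $e'$, respectively.
\item[\rm(b)] The simple $kGe$-modules can be labelled $S_i$ $(i\in I)$ so that $k\otimes X_i$ has the composition factor $S_i$ once, and otherwise only factors $S_j$ with $j<i$. The same holds for the $X_i'$ and the simple $kG'e'$-modules $S_i'$.
\item[\rm(c)] For all $\alpha\in K$ and $i\in I$, there is an isomorphism of chains $c_i\to c_{\alpha i}$ which induces $\alpha$.
\item[\rm(d)] If $\ell=2$, then $\theta=1$ for every $c_i$.
\end{enumerate}
\end{Proposition}

By taking tensor products and product orders, it suffices to treat a single component, by a construction compatible with isomorphisms between components.

\section{Linear and unitary groups, and the prime $2$}\label{sec:nilp}

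In this section $E$ has one component. Either its involution is non-trivial, or $\ell=2$.

Let $\fg\subseteq A$ be the Lie algebra of skew-adjoint elements, and let $\nu\in\fg$ be nilpotent. An $\mathfrak{sl}_2$-triple gives a grading $V=\bigoplus V(i)$ in which $\nu$ has degree $-2$. Spaces of homomorphisms carry the induced gradings. The generalised Gelfand--Graev character of $\nu$ is
\[
\Gamma_\nu:=|\fg(1)|^{-1/2}\Ind_{\exp\fg(\ge2)}^G\bigl(\exp x\mapsto\psi\kappa(\nu,x)\bigr).
\]
It is induced from a character of a $p$-subgroup \cite{Kaw85}, so it is the character of a projective $\cO G$-module. It vanishes off the unipotent elements. Since $\fg(\ge2)^\perp=\fg(\ge-1)$, for nilpotent $y$ we have
\begin{equation}\label{eq:gggr}
\Gamma_\nu(\exp y)=\frac{1}{|\fg(1)|^{1/2}\,|\fg(\ge2)|\,|\fg(\ge-1)|}\sum_{g\in G}\ \sum_{\mu\in\nu+\fg(\ge-1)}\psi\kappa(g\mu g^{-1},y).
\end{equation}

Let $V_\nu:=V/\ker\nu$, with the form induced by $(v,\nu v_1)$. This space has the opposite sign to $V$. Let $T_\nu\colon V\to V_\nu$ be the projection, and let $\bar\nu$ be the map induced by $\nu$ on $V_\nu$. Then $T_\nu^*T_\nu=\nu$ and $T_\nu T_\nu^*=\bar\nu$. The grading of $V_\nu$ in which $T_\nu$ has degree $-1$ is a grading for $\bar\nu$.

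The following lemma is a finite-field version of a theorem of Gomez and Zhu \cite{GZ14}. We prove it with characters.

\begin{Lemma}\label{lem:GZ}
Let $W$ have the opposite sign to $V$, with $\dim W\le\dim V_\nu$. Let $\omega$ be the Weil character for $\bV=\Hom_E(V,W)$, and put $\Theta(h):=\langle\omega(\cdot,h),\Gamma_\nu\rangle_G$ for $h\in G(W)$. If $W\not\cong V_\nu$, then $\Theta=0$. If $W=V_\nu$, then $\Theta=\overline{\Gamma_{\bar\nu}}$.
\end{Lemma}

\begin{proof}
Let $\fh$ be the Lie algebra of $G(W)$, and put $\mathcal Z:=\{T\in\bV\mid T^*T\in\nu+\fg(\ge-1)\}$. By (W3), for nilpotent $x$ and $y$ we have
\[
\omega(\exp x,\exp y)=|\bV|^{-1/2}\sum_{T\in\bV}\psi\bigl(\kappa(T^*T,x)-\kappa(TT^*,y)\bigr).
\]
Frobenius reciprocity now gives
\begin{equation}\label{eq:theta}
\Theta(\exp y)=|\fg(1)|^{-1/2}|\bV|^{-1/2}\sum_{T\in\mathcal Z}\psi\bigl(-\kappa(TT^*,y)\bigr).
\end{equation}

Let $C$ be a graded complement to $\ker\nu$ in $V$, and let $T\in\mathcal Z$. On $C$ we can write $(Tc,Tc_1)=(c,\nu uc_1)$, where $u\in1+\End_E(C)(\ge1)$ is self-adjoint for the form $(c,\nu c_1)$. Let $u^{1/2}$ be its unipotent square root. Then $Tu^{-1/2}$ embeds $C\cong V_\nu$ isometrically in $W$. So if $W\not\cong V_\nu$, then $\mathcal Z$ is empty and $\Theta(1)=0$. As $\Theta$ is the character of a module, this proves the first assertion.

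Now let $W=V_\nu$. Suppose that $h$ has semisimple part $s\ne1$, and write $W=W^s\perp W_1$. For unipotent $g\in G$, the factor of $\omega(g,h)$ belonging to $W_1$ is a sign independent of $g$, by (W2). The first assertion, applied to $W^s$, gives $\Theta(h)=0$.

It remains to evaluate \eqref{eq:theta}. Put $\mathcal A:=T_\nu+\bV(\ge0)\subseteq\mathcal Z$. For $T\in\mathcal Z$, the kernel of $T$ is a complement to $C$. The component of lowest degree of any vector in $\ker T$ lies in $\ker\nu$. Hence the projection $\pi$ onto $C$ along $\ker T$ differs from the graded projection by a map of positive degree. So $T_\nu u^{1/2}\pi$ lies in $\mathcal A$. It pulls the form of $W$ back to the same form as $T$ does, and therefore $T\in G(W)\mathcal A$. Every element of $\mathcal A$ maps $V(\ge i)$ onto $W(\ge i-1)$ and induces $T_\nu$ on the associated graded spaces. It follows that
\[
\mathcal Z\cong G(W)\times^{\exp\fh(\ge1)}\mathcal A .
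\]

As $T_\nu^*$ is injective, $\delta\mapsto\delta T_\nu^*+T_\nu\delta^*$ maps $\bV(i+1)$ onto $\fh(i)$. Solving degree by degree, we see that $T\mapsto TT^*$ maps $\mathcal A$ onto $\bar\nu+\fh(\ge-1)$ with fibres of equal size. Also $|\mathcal A|=|\bV|^{1/2}|\bV(0)|^{1/2}$. Comparing \eqref{eq:theta} with \eqref{eq:gggr}, we obtain
\[
\Theta=\Bigl(\frac{|\bV(0)|}{|\fg(1)|\,|\fh(1)|}\Bigr)^{1/2}\,\overline{\Gamma_{\bar\nu}} .
\]
Let $v_i$ be the $E$-rank of $V(i)$. Then $W(i)$ has rank $v_{|i|+1}$. The logarithms to the base $|E|$ of $|\fg(1)|$, $|\fh(1)|$ and $|\bV(0)|$ are therefore
\[
\sum_{i\ge0}v_iv_{i+1},\qquad\sum_{i\ge1}v_iv_{i+1},\qquad v_0v_1+2\sum_{i\ge1}v_iv_{i+1}.
\]
So the constant is $1$.
\end{proof}

\begin{Lemma}\label{lem:count}
The number of simple $kGe$-modules equals the number of nilpotent $G$-orbits in $\fg$.
\end{Lemma}

\begin{proof}
For linear and unitary groups the unipotent characters form a basic set \cite{GH91}, and both sets are indexed by partitions. For $\ell=2$ we follow the counting argument of \cite{Gec94}. Let $G^\circ$ be $\Sp(V)$ or $\SO(V)$. The semisimple classes of odd order in $G^\circ$ and in its dual correspond through their eigenvalues different from $1$, and the centralisers are dual Levi subgroups. By \cite[Th\'eor\`eme 2.3]{Bro90}, Lusztig induction identifies the span of the Brauer characters in the series of $s$ with that of the principal block of $C_{G^\circ}(s)$. These identifications are compatible with conjugation by $G$. As $|G:G^\circ|\le2$, the simple $kG$-modules correspond to the $G$-orbits of simple $kG^\circ$-modules. Taking $G$-invariants gives
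\[
|\mathrm{IBr}(G)|=\sum_s|\mathrm{IBr}(B_0(C_G(s)))|,
\]
where $s$ runs over the semisimple classes of $G$ of odd order. The left side is also the number of $2$-regular classes, which is the sum over $s$ of the number of unipotent classes of $C_G(s)$. By induction on $\dim V$, the terms with $s\ne1$ agree. Hence so do the terms with $s=1$.
\end{proof}

We use two known properties of the theta correspondence, see \cite{AM93,AMR96,PanL}. Let $\chi\otimes\chi_1$ be a constituent of the Weil character of $G(V)\times G(W)$. For orthogonal groups, Lusztig series refer to the restriction to $\SO$.
\begin{enumerate}
\item[(T1)] If $\chi_1$ lies in a Lusztig series with $s^2=1$, then so does $\chi$.
\item[(T2)] For linear and unitary groups the same holds with $s=1$, after twisting $\omega$ by a linear character of order at most $2$ which depends only on the ranks.
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{prop:triang} in the present cases]
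Let $I$ be the set of nilpotent orbits. Put $\nu_1<\nu$ if $(\rk\nu_1,\rk\nu_1^2,\dots)$ is lexicographically smaller than $(\rk\nu,\rk\nu^2,\dots)$. Attach to $\nu$ the spaces $V_j:=V/\ker\nu^j$, with the forms $(v,\nu^jv_1)$. Take $\theta=1$ if $\ell=2$, and otherwise take the product of the twists in (T2). Then (d) holds, and (a) follows from (T1) and (T2). A similitude carrying $\nu$ to $\nu_1$ induces similitudes of all the $V_j$ with the same multiplier. This gives (c).

The orbit of $\nu$ is determined by the forms on the multiplicity spaces of its Jordan blocks. So $I$ does not change under extensions of odd degree. The space $V_j$ involves exactly the blocks of size greater than $j$. By Witt cancellation, the isometry types of the $V_j$ therefore determine the orbit.

Up to linear characters, which do not affect multiplicities with the characters $\Gamma$, we have $X_\nu=(\omega\otimes X_{\bar\nu})^{G(V_\nu)}$. Lemma~\ref{lem:GZ} and induction on $\dim V$ now give
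\[
\langle X_\nu,\Gamma_\nu\rangle=1,\qquad\langle X_\nu,\Gamma_{\nu_1}\rangle=0\ \text{ unless }\nu_1\le\nu .
\]
Hence $k\otimes X_\nu$ has a unique composition factor $S_\nu$ whose projective cover occurs in $\Gamma_\nu$, and it has multiplicity one. If $S_{\nu_1}$ occurs in $k\otimes X_\nu$, then $\nu_1\le\nu$. So the $S_\nu$ are pairwise distinct, and by Lemma~\ref{lem:count} they are all the simple modules. The same argument applies to $V'$. This proves (b).
\end{proof}

\section{Symplectic and orthogonal groups at odd primes}\label{sec:symb}

Now $\ell$ is odd, $E=\bF_q$ and $\dim V$ is even. We use only even-dimensional spaces, and we write $\sgn$ for the determinant character of an orthogonal group.

The unipotent characters $\rho_\Lambda$ of $G$ are rational and are labelled by Lusztig's symbols $\Lambda$ of rank $\frac12\dim V$. The defect is $1$, $0$ or $2$ modulo $4$ for $\Sp$, $\mathrm O^+$ or $\mathrm O^-$, respectively. For orthogonal groups, interchanging the rows corresponds to tensoring with $\sgn$. Write all symbols for $G$ with the same large number $t$ of entries. The sum of the entries is then $\frac12\dim V+\lfloor(t-1)^2/4\rfloor$.

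Write $\Lambda_1\succ\Lambda$ if the decreasing sequence of all entries of $\Lambda_1$ strictly dominates that of $\Lambda$. Up to a constant, Lusztig's invariant $a(\Lambda)$ is the sum of the minima of all pairs of entries. So $\Lambda_1\succ\Lambda$ implies $a(\Lambda_1)<a(\Lambda)$. We need two results.
\begin{enumerate}
\item[(U1)] The simple $kGe$-modules can be labelled $S_\Lambda$ so that the reduction of $\rho_\Lambda$ contains $S_\Lambda$ once, and otherwise only modules $S_{\Lambda_1}$ with $a(\Lambda_1)<a(\Lambda)$.
\end{enumerate}
This is \cite[Theorem A]{BDT20} for $\Sp$ and $\SO$. It passes to $\mathrm O(V)$ by Clifford theory, as $\ell$ is odd.
\begin{enumerate}
\item[(U2)] Twist the Weil character of $G\times G(W)$ by a suitable power of $\sgn$, depending only on the dimensions and on $q$ modulo $4$. Let $\Xi$ be a symbol for $G(W)$ with $t-1$ entries. Then $(\omega\otimes\rho_\Xi)^{G(W)}$ is the multiplicity-free sum of the $\rho_\Lambda$ whose rows $(x_i)$, $(y_i)$ interlace the rows $(x_i^-)$, $(y_i^-)$ of $\Xi$ as follows:
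\[
x_1>x_1^-\ge x_2>\dots>x_b^-\ge x_{b+1},\qquad y_1^-\ge y_1>y_2^-\ge\dots>y_c^-\ge y_c .
\]
Which rows play which role depends only on the type of the orthogonal group, and the roles are interchanged when the type changes.
\end{enumerate}
This was conjectured in \cite{AMR96} and is proved in \cite{PanH,MQZ}.

\begin{proof}[Proof of Proposition~\ref{prop:triang} in the remaining case]
We construct for each $\Lambda$ a chain such that
\begin{equation}\label{eq:dom}
X_\Lambda=\rho_\Lambda+\text{(a sum of characters $\rho_{\Lambda_1}$ with $\Lambda_1\succ\Lambda$)}.
\end{equation}
This is trivial if $V=0$. Otherwise let $x$ be a largest entry of $\Lambda$. We may assume that it lies in the row $(x_i)$ of (U2). Indeed, if $G$ is symplectic we choose the type of $W$ accordingly, and if $G$ is orthogonal we twist by $\sgn$ if necessary. Deleting $x$ gives a symbol $\Lambda^-$ for a group $G(W)$. The rank drops by $x-\lfloor(t-1)/2\rfloor$. This number is non-negative, and it is positive if $G$ is orthogonal. So by induction $X_{\Lambda^-}$ is defined, and we put $X_\Lambda:=(\omega\otimes X_{\Lambda^-})^{G(W)}$. The twists are recorded in $\theta$.

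Let $\rho_\Xi$ occur in $X_{\Lambda^-}$, and let $\rho_{\Lambda_1}$ occur in its lift. By (U2), $\Lambda_1$ is obtained from $\Xi$ by lowering entries, by a total amount $\delta\ge0$ say, and adjoining one new entry. Comparing sums shows that the new entry is $x+\delta$. Hence the sum of the $j$ largest entries of $\Lambda_1$ is at least $x$ plus the sum of the $j-1$ largest entries of $\Xi$. By induction this is at least the sum of the $j$ largest entries of $\Lambda$. Equality for all $j$ forces $\delta=0$ and $\Xi=\Lambda^-$, and then $\Lambda_1=\Lambda$. Since $\Lambda$ itself satisfies the conditions in (U2), we get \eqref{eq:dom}.

Let $I$ be the set of symbols, with $\Lambda_1<\Lambda$ if $a(\Lambda_1)<a(\Lambda)$, and let $K$ act trivially on $I$. The construction is the same for $q$ and for $q^r$, because $q^r\equiv q\pmod4$. So (a) and (b) follow from \eqref{eq:dom} and (U1). Finally (c) holds because even-dimensional spaces admit similitudes with every multiplier.
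\end{proof}

\section{Positivity of the Glauberman bimodule}\label{sec:pos}

Let $V$ be admissible and put $D:=G'\rtimes K$. We regard $\cO G'$ as a $D$-module, with $G'$ acting by right multiplication and $K$ by automorphisms. It is the permutation module on the cosets of $K$. The modules $\varepsilon_j\cO\hat G\hat ee'$ are direct summands of it. We put
\[
\gamma_V:=\sum_j\zeta^j[\varepsilon_j\cO\hat G\hat ee'].
\]
Every $D$-module is a $(G,G')$-bimodule through $g\cdot m:=({}^gm)g$. In this way $\gamma_V$ gives $\gamma_Ge'$.

The modules $X_i'$ are $\sigma$-stable. By Proposition~\ref{prop:triang}(b), so are the $S_i'$, and hence $e'f=e'$. Similarly, parts (b) and (c) show that ${}^\alpha S_i\cong S_{\alpha i}$ and ${}^\alpha S_i'\cong S'_{\alpha i}$ for $\alpha\in K$.

\begin{Proposition}\label{prop:pos}
We have $\gamma_V=[M]$ for an $\cO D$-module $M$, and $M\otimes_{G'}S_i'\cong S_i$ for all $i\in I$.
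\end{Proposition}

\begin{proof}
We argue by induction on $\dim A$.

\smallskip\noindent
\textbf{Step 1: the non-projective terms.}
Let $U$ be an indecomposable term of $\gamma_V$ with vertex $Q\ne1$. We may take $Q\le K$, and then $N_D(Q)=C_{G'}(Q)\rtimes N_K(Q)$. By \cite{Bro85}, the coefficient of $U$ in $\gamma_V$ equals the coefficient of $U(Q)$ in $\gamma_V(Q)$. By Lemma~\ref{lem:local}, $\gamma_V(Q)$ is obtained from $k\otimes\gamma_{V_Q}$ through the action of $N_K(Q)$ on $A^Q$. As $A^Q\ne A$, it is effective by induction. So the coefficient of $U$ is a positive integer.

Write $\gamma_V=[M]+\Pi$, where $M$ collects all terms whose coefficients are positive integers. All terms of $\Pi$ are then projective. Call $i\in I$ \emph{good} if $M\otimes_{G'}S_i'\cong S_i$ and $U\otimes_{G'}S_i'=0$ for every term $U$ of $\Pi$. It suffices to show that every $i$ is good. So we fix $i$ and assume that all $j<i$ are good.

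\smallskip\noindent
\textbf{Step 2: an auxiliary Glauberman pair.}
Let $K_i$ be the stabiliser of $i$ in $K$. Let $\cN$ be the group of those automorphisms of the chain $c_i$ which induce elements of $K_i$, taken modulo the diagonal scalars $E^\times$. It acts on $\bV$. By Proposition~\ref{prop:triang}(c) it is an extension of $K_i$ by $H$. Let $\cN'$ be the group generated by $\cN$ and $G'\times H'$ among the automorphisms of the extended chain, again modulo scalars. It is an extension of $K_i':=(G'/Z')K_i$ by $H'$, and $(\cN,\cN')$ is a Glauberman pair.

If $\ell$ is odd, we replace both groups by their direct products with $\{\pm1\}$, acting by scalars on $\omega$ and $\omega'$. We then map $G'\times H'$ into $\cN'$ by $x\mapsto(x,\theta'(x))$. In all cases put
\[
L:=\cN/H,\qquad L':=\cN'/H'.
\]
These are central extensions of $K_i$ and $K_i'$ by the same $\ell'$-group. The module $X_i$ extends to $L$, and $X_i'$ extends to $\hat L$. As $Z'$ acts trivially on $S_i'$, the image of $G'$ in $L'$ is the normal subgroup $G'/Z'$. Lemmas~\ref{lem:weil} and~\ref{lem:fixed}(b) give $\tau(X_i')=[X_i]$. Writing $X':=k\otimes X_i'$ and $X:=k\otimes X_i$, we obtain
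\begin{equation}\label{eq:match}
\tau(X')=[X].
\end{equation}

For a $D$-module $U$ and a $kL'$-module $Y$, the group $L$ acts diagonally on $U\otimes_{G'}Y$. This functor is given by the $(L,L')$-bimodule $U\otimes_{G'}kL'$, which is projective if $U$ is projective. The element $z$ of $\hat L$ is the image of that of $\hat G$, so $\gamma_V$ gives the virtual bimodule $\gamma:=k\otimes\gamma_Le'$.

Let $\Phi:=M\otimes_{G'}-$, a functor from $kL'e'$-modules to $kL$-modules. Its bimodule is projective on either side, and differs from $\gamma$ by projective bimodules. By Lemma~\ref{lem:orth}, $\Phi$ followed by its adjoint is stably isomorphic to the identity. So $\Phi$ is fully faithful on stable categories.

\smallskip\noindent
\textbf{Step 3: stripping off.}
Let $\cS'$ be the set of simple $kL'$-modules lying over some $S_j'$ with $j<i$, and define $\cS$ similarly. Since these $j$ are good, $M$ induces a $K_i$-equivariant Morita equivalence between $\prod_{j<i}\End_k(S_j')$ and $\prod_{j<i}\End_k(S_j)$. By Clifford theory, $\Phi$ maps $\cS'$ bijectively to $\cS$. Moreover $\gamma Y=[\Phi Y]$ whenever all composition factors of $Y$ lie in $\cS'$.

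By Proposition~\ref{prop:triang}(b), $X'$ has exactly one composition factor $\tilde S'$ outside $\cS'$ as an $L'$-module, and $\tilde S'$ extends $S_i'$. Likewise $X$ has exactly one composition factor $\tilde S$ outside $\cS$, and $\tilde S$ extends $S_i$. Write $X'=\bigoplus_j\lambda^jY_j$ as in Section~\ref{sec:pre}. Then \eqref{eq:match} reads
\[
\sum_j\zeta^j\,\gamma Y_j=[X].
\]
Suppose that $\tilde S'$ occurs in $Y_{j_0}$. Comparing the coefficients of $\tilde S$ in $G_0(kL)\otimes\bZ[\zeta]$ shows that an integer multiple of $\zeta^{j_0}$ equals $1$. As $r$ is odd, $j_0=0$.

The virtual module $\gamma Y_0-[\Phi Y_0]$ is a combination of projective modules, and its image lies in $G_0(kL)$. The Cartan matrix is non-singular, so its coefficients are rational. Therefore $\sum_{j\ne0}\zeta^j[\Phi Y_j]=[X]-\gamma Y_0$ has rational coefficients. This forces the modules $\Phi Y_j$ with $j\ne0$ to be isomorphic to one another. Hence
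\begin{equation}\label{eq:exact}
\gamma Y_0=[Y],\qquad\text{where }Y:=X\oplus\Phi Y_1 .
\end{equation}

We apply Lemma~\ref{lem:strip} to $Y_0$ and $Y$. Condition (i) holds by construction, and (ii) follows from \eqref{eq:exact}. For (iii), extend $\dim\Hom$ to a sesquilinear form on virtual modules. By adjunction and Lemma~\ref{lem:orth}, $\gamma$ preserves this form. So (iii) follows from \eqref{eq:exact} and the equality $\gamma T=[\Phi T]$ for $T\in\cS'$.

By the first conclusion of the lemma, $\gamma\tilde S'-[\tilde S]$ is a combination of projective modules. By the second conclusion and \eqref{eq:exact}, its image in $G_0(kL)\otimes\bZ[\zeta]$ is zero. Using the Cartan matrix again, we get
\begin{equation}\label{eq:simple}
\gamma\tilde S'=[\tilde S].
\end{equation}

\smallskip\noindent
\textbf{Step 4: the projective terms.}
Let $J$ be as in Lemma~\ref{lem:projfree}, and recall that $K_i$ is the stabiliser of $S_i'$ in $K$. By Clifford theory, $-\otimes_{G'}\tilde S'$ is an equivalence from the $\cO D/J$-modules belonging to the $K$-orbit of $S_i'$ to the $kL$-modules on which $\ker(L\to K_i)$ acts as it does on $\tilde S'$.

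So Lemma~\ref{lem:projfree} has two consequences. If $U$ is a non-projective term of $\gamma_V$, then $U\otimes_{G'}\tilde S'$ has no non-zero projective summand. If $U$ is a projective term with $U\otimes_{G'}S_i'\ne0$, then $U\otimes_{G'}\tilde S'$ is indecomposable projective and determines $U$. By \eqref{eq:simple}, the coefficient of such a term is the multiplicity of $U\otimes_{G'}\tilde S'$ as a summand of $\tilde S$. This is a non-negative integer, so $U$ is not a term of $\Pi$. Now \eqref{eq:simple} says that $M\otimes_{G'}\tilde S'\cong\tilde S$. Thus $i$ is good.
\end{proof}

\section{Proofs of Theorem~\ref{thm:main} and Theorem~\ref{thm:glauberman}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:glauberman}]
Hypothesis~\ref{hyp} holds with $N=2n$, and $G:=G(q)$ is the isometry group of an admissible space. Let $M$ be as in Proposition~\ref{prop:pos}.

(a) As a $(G,G')$-bimodule, $M$ is a sum of direct summands of $\cO G'$. So it is an $\ell$-permutation module with diagonal vertices, and it is projective on either side. It sends each irreducible character in $e'$ to its Glauberman correspondent, the sign being positive because $M$ is a module. By Watanabe's theorem these correspondents form a union of blocks. This union is $e$, because $M\otimes_{G'}S_i'\cong S_i$ for all $i$. By \cite[Th\'eor\`eme 0.2]{Bro90}, a bimodule which is projective on either side and induces a bijection of irreducible characters gives a Morita equivalence.

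(b) The summand of $M$ belonging to the principal blocks is an indecomposable summand of $\Ind_{\Delta G}^{G\times G'}\cO$. It sends the trivial character to the trivial character, so it has a trivial quotient. Hence it is $\Sc(G\times G',\Delta G)=\Sc(G\times G',\Delta P)$.

(c) Let $G^\circ$ be the subgroup of determinant $1$. If $G$ is orthogonal or symplectic, put $G_1:=G$. Otherwise let $G_1$ consist of the elements whose determinant is an $\ell$-element. In the latter case $e_{G^\circ}$ is the orthogonal sum of the twists of $e$ by the characters of $G/G_1$. So in all cases multiplication by $e$ is an isomorphism $\cO G_1e_{G^\circ}\to\cO Ge$. The same holds for $G'$, and we may restrict $M$ to $G_1\times G_1'$.

The groups $G_1/G^\circ$ and $G_1'/G'^\circ$ are equal. We claim that $M$ is induced from the normal subgroup $\{(g,g')\mid\det g=\det g'\}$ of $G_1\times G_1'$. If $G_1/G^\circ$ is an $\ell$-group, this follows from Green's indecomposability theorem. Otherwise $G$ is orthogonal and $\ell$ is odd. Then $\hat ee'$ is supported on $G'^\circ\langle\sigma\rangle$, so $\gamma_Ge'=[M]$ is invariant under twisting by $\sgn\otimes\sgn$. The claim follows by Clifford theory for a subgroup of index $2$.

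Thus $M$ is a $G_1/G^\circ$-graded Morita bimodule. By \cite{Mar96}, its identity component induces a Morita equivalence between $\cO G^\circ e_{G^\circ}$ and $\cO G'^\circ e_{G'^\circ}$. This component is again an $\ell$-permutation module.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:cont}(b) we may exclude $\SO_{2n+1}$ when $\ell$ is odd. Choose $t$ such that Theorem~\ref{thm:cont}(a) holds for both $q_1$ and $q_2$. These two numbers generate the same subgroup of $(\bZ/\ell^t)^\times$. So there is an integer $b>1$, prime to $2\ell(\ell-1)$, with $q_1^b\equiv q_2\pmod{\ell^t}$. Put $2^s:=(b-1)_2$ and $m:=2^{s+1}\ell^t(\ell-1)$. By Dirichlet's theorem there is a prime $p\equiv q_1\pmod{\ell^t}$ with $p>\max(\ell,8n+4)$.

As $p\nmid m$, the polynomial $x^{2^s}-p$ is irreducible over the $m$-th cyclotomic field, by Eisenstein's criterion. So its splitting field over that field has an automorphism which raises the $m$-th roots of unity to the power $b$ and fixes a root of the polynomial. By Chebotarev's theorem there are infinitely many primes $r\equiv b\pmod m$ such that $p$ is a $2^s$-th power modulo $r$. For these primes $(r-1)_2=2^s$, so $p$ has odd order modulo $r$. If $r$ is large, Theorem~\ref{thm:glauberman} applies to $p$ and $r$. Moreover $p^r\equiv q_1^b\equiv q_2\pmod{\ell^t}$.

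We now pass from $q_1$ to $p$ by Theorem~\ref{thm:cont}(a), from $p$ to $p^r$ by Theorem~\ref{thm:glauberman}, and from $p^r$ to $q_2$ by Theorem~\ref{thm:cont}(a).
\end{proof}

\appendix

\section{On continuity in $q$}\label{app}

Over $\bF_\ell$, continuity in $q$ is due to Eteve \cite{Ete26}, as is the idea of proving it with Soergel bimodules. We need it over $\cO$ and for groups with disconnected centre, so we include a proof.

\begin{Theorem}\label{thm:cont}
\begin{enumerate}
\item[\rm(a)] Let $G$ be the series of finite reductive groups given by a based root datum with an automorphism $\phi$ of finite order. For each prime power $q$ prime to $\ell$ there is $t\ge1$ such that $\cO G(q)e_{G(q)}$ and $\cO G(q_1)e_{G(q_1)}$ are Morita equivalent for all prime powers $q_1\equiv q\pmod{\ell^t}$.
\item[\rm(b)] For odd $\ell\nmid q$, the sums of the unipotent blocks of $\cO\Sp_{2n}(q)$ and $\cO\SO_{2n+1}(q)$ are Morita equivalent.
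\end{enumerate}
\end{Theorem}

It suffices to work over a finite extension $\cO_0\subseteq\cO$ of $\bZ_\ell$. Let $F$ be the Frobenius map, $W$ the Weyl group and $Y$ the cocharacter lattice. Put $R:=\cO_0[[Y\otimes\bZ_\ell]]$. Let $R_w$ be the bimodule $R$ twisted by $w\in W$. For a simple reflection $s$ with coroot $\alpha_s^\vee$, put $a_s:=e^{\alpha_s^\vee}-1\in R$. We quote the following facts about the unipotent free-monodromic Hecke category $\mathcal H$.

\begin{enumerate}
\item[(H1)] $\mathcal H$ has standard and costandard objects $\Delta_w$, $\nabla_w$, and its unit is $\Delta_1=\nabla_1$. The complex $\mathrm{RHom}(\Delta_v,\nabla_w)$ is $R$ if $v=w$ and is $0$ otherwise. The tilting objects form a rigid monoidal subcategory $\mathcal T$ which generates $\mathcal H$. They are the summands of sums of products of objects $T_s$, and products of length at most that of the longest element suffice. There are exact sequences $\Delta_s\hookrightarrow T_s\twoheadrightarrow\Delta_1$ and $\Delta_1\hookrightarrow T_s\twoheadrightarrow\nabla_s$, and the composite $\Delta_1\to T_s\to\Delta_1$ is a unit multiple of $a_s$.
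\item[(H2)] The action on the Whittaker category gives an $F$-equivariant monoidal functor $\mathsf V$ from $\mathcal T$ to $R$-bimodules. It carries standard and costandard filtrations to filtrations by the corresponding bimodules $R_w$.
\item[(H3)] The derived category of the unipotent blocks is the categorical trace of $F$ on $\mathcal H$. The trace functor $\mathrm{ch}$ sends $\mathcal T$ to a generating family of finitely generated projective modules.
\end{enumerate}
For (H1) and (H2) see \cite{BR22,Ete25} and \cite[Section 4]{Zhu25}. For (H3) see \cite{Ete24a,Ete24b} and, independently, \cite[Section 4]{Zhu25}.

\begin{proof}[Proof of Theorem~\ref{thm:cont}]
Morphisms in the trace of a rigid monoidal category are computed by a derived coend. As $\mathcal T$ has no morphisms of non-zero degree, taking degree $0$ in (H3) gives
\begin{equation}\label{eq:coend}
\Hom(\mathrm{ch}X_1,\mathrm{ch}X_2)=\int^{X\in\mathcal T}\Hom\bigl(X_1\star F(X),\,X\star X_2\bigr),
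\end{equation}
where composition multiplies the objects $X$.

We first describe $\mathcal T$. An object $X\in\mathcal T$ has a subobject $\Delta_1^{\oplus m}$ whose quotient is filtered by objects $\nabla_w$ with $w\ne1$. There are no non-zero bimodule maps $R\to R_w$ for $w\neq1$. Hence $\Hom(\Delta_1,X)\to\Hom_{R\text{-}R}(R,\mathsf VX)$ is bijective, and its target is a direct summand of $\mathsf VX$ as a left $R$-module. By rigidity, $\mathsf V$ is fully faithful. Moreover, the bimodule maps between objects in its image form an $R^W$-direct summand of the left $R$-linear maps.

The two exact sequences in (H1) exhibit $\mathsf VT_s$ as a subdirect product of $R$ and $R_s$, glued along $R/a_sR$. So
\[
\mathsf VT_s\cong B_s:=\{(x,y)\in R\oplus R_s\mid x\equiv y\bmod a_s\}.
\]
Let $\cC$ be the monoidal category whose objects are the words in the $B_s$, with bimodule maps as morphisms. The automorphism $\phi$ and the group $\bZ_\ell^\times$ act on $R$ and on the family $(B_s)$, hence on $\cC$. The Frobenius map acts as $q\phi$. For $u\in\bZ_\ell^\times$, let $\mathcal E_u$ be the algebra defined by the right side of \eqref{eq:coend}, with $(\cC,u\phi)$ in place of $(\mathcal T,F)$. Here $X_1$ and $X_2$ run over the words of length at most that of the longest element. If $u=q$ is a prime power, then $\mathcal E_q$ is an $\cO_0$-order Morita equivalent to the sum of the unipotent blocks of $G(q)$.

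This algebra depends only on $Y\otimes\bZ_\ell$ with the actions of $W$ and $q\phi$, and on the submodules $\bZ_\ell\alpha_s^\vee$. For odd $\ell$ these data agree for $\Sp_{2n}$ and $\SO_{2n+1}$. This proves (b).

For (a), let $\fm$ be the maximal ideal of $R^W$, which acts centrally on $\cC$ and on every $\mathcal E_u$. Fix $m\ge1$, and choose $c$ such that $\fm^c$ annihilates the finite ring $\mathcal E_q/\ell^m$. An open subgroup of $\bZ_\ell^\times$ acts trivially on the finite sets $R/\fm^{c+1}R$ and $B_s/\fm^{c+1}B_s$. By the direct summand property above, it acts trivially on $\cC/\fm^{c+1}$. So if $q_1$ is close to $q$, then
\[
\mathcal E_{q_1}/\fm^{c+1}\cong\mathcal E_q/\fm^{c+1}
\]
as $R^W$-algebras. By Nakayama's lemma, $\fm^c$ annihilates $\mathcal E_{q_1}/\ell^m$ as well. Hence $\mathcal E_{q_1}/\ell^m\cong\mathcal E_q/\ell^m$. By Higman's theorem \cite{Hig59}, an order in a separable algebra is determined among all orders by its reduction modulo a sufficiently high power of $\ell$. Taking $m$ large gives $\mathcal E_{q_1}\cong\mathcal E_q$.
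\end{proof}

\end{document}
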